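\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}[defn]{Example}
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{open}{Question}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}

\title{Quartic and Quadratic Equations \\ for Chow Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical equations of the Chow variety of $k$-cycles of degree $d$ in $\PP^n$ have degrees that grow with $d$. We show that, for $1\le k\le n-2$ and all $d$, it is cut out by explicit quartics, up to additional irreducible components which we determine. The quartics say that the logarithm of a Chow form solves a linear differential equation of order four. This equation singles out the first and the last coisotropic hypersurface of a projective variety. After the second Veronese embedding of $\PP^n$, every Chow variety is exactly an intersection of quadrics. The quartics are optimal: for large $d$, no cubic vanishes on the Chow variety, and every equation of a fixed degree is a consequence of the quartics.
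\end{abstract}

\section{Introduction}

A subvariety of $\PP^n$ of dimension $k$ is encoded by its \emph{Chow form}, the equation of the set of all $(n-k-1)$-planes that meet it. The Chow forms of all effective $k$-cycles of degree $d$ make up the \emph{Chow variety}~\cite{CvdW}. Finding its equations means deciding which forms on a Grassmannian are Chow forms, a problem that goes back to Cayley~\cite{Cay}.

The modern answers, due to Green and Morrison~\cite{GM} and to Gel'fand, Kapranov and Zelevinsky~\cite[Ch.~4]{GKZ}, start from the fact that Chow hypersurfaces are \emph{coisotropic}: their conormal vectors have rank one. They impose differential conditions on a form $F$ that have to hold \emph{modulo $F$}. Eliminating this divisibility condition gives equations whose degrees grow with $d$. Catanese~\cite{Cat} took up the question whether equations of degree two and three suffice. The ideal is known for curves of degree two in $\PP^3$~\cite{BKLS}.

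We replace the conditions modulo $F$ by \emph{linear} differential equations for $\log F$, which hold on the whole Grassmannian. A linear equation of order $e$ for $\log F$ gives equations of degree $e$ in the coefficients of $F$, whatever the degree of $F$ is. Coisotropy reappears as the vanishing of the highest pole.

Kohn and Mathews~\cite{KM} attach to a variety $X\subset\PP^n$ a series of strongly coisotropic varieties $\mathcal G_\ell(X)\subset\Gr(\ell,\PP^n)$. These are hypersurfaces for $\operatorname{codim}X-1\le\ell\le\dim X^\vee$, and projective duality reverses the series. It turns out that linear equations detect precisely the two ends of this range.

The results are stated in Subsection~\ref{ssec:results}, followed by open problems and related work. Section~\ref{sec:prelim} contains the preliminaries. We treat the quartics in Section~\ref{sec:quartic}, the quadrics in Section~\ref{sec:quadric}, and optimality in Section~\ref{sec:optimal}.

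\subsection{Results}\label{ssec:results}

We work over $\CC$. Let $\PP^n=\PP(V)$, let $0\le k\le n-1$, and put $\ell:=n-k-1$ and $G:=\Gr(\ell,\PP^n)$. A point of $G$ is the common zero locus of $k+1$ independent linear forms $u=(u_0,\ldots,u_k)\in U:=(V^*)^{k+1}$. The forms of degree $d$ on $G$ are
\[
B_d:=\{F\in\CC[U]\mid F(gu)=\det(g)^dF(u)\text{ for all }g\in\GL_{k+1}\}.
\]
For a closed subset $Y\subset\PP^n$, let $C_{k,d}(Y)\subset\PP(B_d)$ be the Chow variety of effective $k$-cycles of degree $d$ on $Y$. We write $C_{k,d}:=C_{k,d}(\PP^n)$.

If $W\subset(\PP^n)^*$ is irreducible of dimension $\ell$, the subspaces $L\in G$ that lie in some hyperplane $H\in W$ form a hypersurface. We call its equation the \emph{dual Chow form} of $W$. Thus Chow forms define the hypersurfaces $\mathcal G_\ell(X)$ with $\ell=\operatorname{codim}X-1$, and dual Chow forms define those with $\ell=\dim X^\vee$.

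For $\alpha\in V^*$, let $\partial_{i,\alpha}$ be the derivative with respect to $u_i$ in the direction $\alpha$. For $k\ge1$ we use Cayley's operators
\[
\Omega_{\alpha\beta}:=\partial_{0,\alpha}\partial_{1,\beta}-\partial_{0,\beta}\partial_{1,\alpha}.
\]

\begin{thm}\label{thm:quartic}
Let $1\le k\le n-2$. A nonzero form $F\in B_d$ satisfies
\begin{equation}\label{eq:Q}
F^4\cdot\Omega_{\alpha\beta}^2\log F=0\qquad\text{for all }\alpha,\beta\in V^*
\end{equation}
if and only if each irreducible factor of $F$ is a Chow form or a dual Chow form. \hfill\emph{(Proof in Subsection~\ref{ssec:converse})}
\end{thm}

The left side of \eqref{eq:Q} is a polynomial in $u,\alpha,\beta$. Its coefficients are \emph{quartic} forms in the coefficients of $F$. We write $I_{k,d}$ for the ideal generated by these quartics, and $Q_{k,d}\subset\PP(B_d)$ for their zero set. The dual Chow forms only add irreducible components, and they disappear on most ambient varieties.

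\begin{thm}\label{thm:components}
Let $1\le k\le n-2$ and $d\ge1$.
\begin{enumerate}
\item Every irreducible component of $C_{k,d}$ is an irreducible component of $Q_{k,d}$. The two sets agree in a Zariski neighborhood of every cycle that has no linear component.
\item If $Y\subset\PP^n$ is the zero set of forms of degree at most $e$ and contains only finitely many $k$-planes, then $C_{k,d}(Y)$ is the zero set of forms of degree at most $\max(4,e)$. \hfill\emph{(Proof in Subsection~\ref{ssec:components})}
\end{enumerate}
\end{thm}

\begin{example}\label{ex:P3}
Let $k=1$ and $n=3$. The charts of $\Gr(1,\PP^3)$ consist of $2\times2$-matrices $A=(a_{ij})$. With $\Box:=\partial_{00}\partial_{11}-\partial_{01}\partial_{10}$, condition \eqref{eq:Q} says that $\Box^2\log F=0$ in every chart. So $\log F$ is biharmonic. The irreducible solutions describe the lines meeting a curve and the lines tangent to a developable surface.

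A linear form $f=c_0+\sum c_{ij}a_{ij}+c\det A$ gives
\[
f^4\,\Box^2\log f=-6\,(c_{00}c_{11}-c_{01}c_{10}-cc_0)^2,
\]
a multiple of the square of the Pl\"ucker relation. The Hurwitz form $F=\det(I+AA^T)$ of a smooth quadric is coisotropic, but it is not a solution, because $\Box^2\log F$ takes the value $4$ at $A=0$. \hfill$\diamondsuit$
\end{example}

On varieties without lines, second derivatives are enough. For a form $q$ on $V$, let $q(\partial_0)$ be the operator obtained by replacing each $\alpha\in V^*$ with $\partial_{0,\alpha}$.

\begin{thm}\label{thm:quadric}
Let $Y\subset\PP^n$ be the zero set of a linear space $\mathcal Q$ of quadrics, and assume that $Y$ contains no line. Let $0\le k\le n-1$. A nonzero form $F\in B_d$ is the Chow form of a cycle on $Y$ if and only if
\begin{equation}\label{eq:q}
F^2\cdot q(\partial_0)\log F=0\qquad\text{for all }q\in\mathcal Q.
\end{equation}
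In particular, $C_{k,d}(Y)$ is an intersection of quadrics. \hfill\emph{(Proof in Section~\ref{sec:quadric})}
\end{thm}

If $Y$ is the zero set of forms of degree at most $2r$ and $r\ge2$, then its Veronese image $v_r(Y)$ is an intersection of quadrics without lines. Hence a single re-embedding works for all dimensions and degrees at once.

\begin{cor}
Let $Y$ be any projective variety. For $r$ as above, all Chow varieties of $v_r(Y)$ are intersections of quadrics. For $Y=\PP^n$ one can take $r=2$.
\end{cor}

Finally, we determine everything that equations of bounded degree can say about $C_{k,d}$.

\begin{thm}\label{thm:optimal}
Let $1\le k\le n-2$ and $m\ge1$. There is an integer $d_0=d_0(n,k,m)$ such that, for $d\ge d_0$ and every form $E$ of degree $m$ on $B_d$, the following are equivalent:
\begin{enumerate}
\item $E$ vanishes on the Chow forms of all sums of $d$ many $k$-planes;
\item $E$ vanishes on $C_{k,d}$;
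\item $E$ lies in the saturation of $I_{k,d}$ with respect to the irrelevant ideal.
\end{enumerate}
If $m\le3$, these conditions force $E=0$. \hfill\emph{(Proof in Section~\ref{sec:optimal})}
\end{thm}

So for large $d$ the ideal of the Chow variety starts in degree exactly four, and no equations of a degree independent of $d$ can remove the additional components of $Q_{k,d}$.

\begin{rem}\label{rem:nonreduced}
Theorem~\ref{thm:components} is set-theoretic, and it has to be. Let $f_1,\ldots,f_d$ be the Chow forms of $d$ general lines in $\PP^3$. By Example~\ref{ex:P3}, the form $\prod(f_i+\varepsilon g_i)$ solves \eqref{eq:Q} modulo $\varepsilon^2$ for all $g_i\in B_1$. This gives a $5d$-dimensional space of tangent vectors at a general point of a component of dimension $4d$. Hence the quartics define a non-reduced scheme. By Theorem~\ref{thm:optimal}, so do all equations of any fixed degree once $d$ is large. \hfill$\diamondsuit$
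\end{rem}

\subsection{Open problems}

We do not determine the full ideal of $C_{k,d}$, and our proof gives no explicit value for $d_0$.

\begin{open}
How fast does $d_0(n,k,m)$ grow with $m$? What is the smallest degree of an equation of $C_{k,d}$ that does not vanish on $Q_{k,d}$?
\end{open}

\begin{open}
Is the Chow variety of $v_2(\PP^n)$ an intersection of quadrics in positive characteristic, where the logarithm no longer sees $p$-th powers?
\end{open}

\subsection{Related work}

The degrees of the equations of Chow and van der Waerden are tabulated in~\cite[\S5.2]{GP}. For $k=0$, Brill's equations have degree $d+1$; see~\cite[Ch.~4, \S2]{GKZ}. Catanese~\cite{Cat} showed that a lift of the variety of coisotropic forms on $\Gr(1,\PP^3)$, which involves auxiliary coordinates, is defined by quadrics. His computations suggested that quadrics and cubics do not define the locus of Chow forms. The ideal of $C_{1,2}(\PP^3)$ is generated by $230$ cubics~\cite{BKLS}, so the restriction to large $d$ in Theorem~\ref{thm:optimal} is needed. Coisotropic hypersurfaces are studied further in~\cite{Koh,KM}, and hypersurfaces of higher conormal rank in~\cite{Pra}.

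Several of our tools are borrowed. That integral transforms on Grassmannians satisfy linear differential equations goes back to John~\cite{Joh}; see also~\cite{GGG}. M\'eo~\cite{Meo} studies the Chow transform of currents from this point of view. The contour integral in Subsection~\ref{ssec:forward} is of the kind used by Penrose~\cite{Pen}, and Subsection~\ref{ssec:converse} uses the classical eikonal and transport equations. Lemma~\ref{lem:recognition} is a local version of the characterizations in~\cite{GM,GKZ}. Section~\ref{sec:optimal} adapts the method of Brion~\cite{Bri}. His theorem implies that, for $k=0$, no equations of a fixed degree exist once $d$ is large. Re-embedding in order to obtain quadrics is Mumford's idea~\cite{Mum}; the point here is that the embedding of $Y$ does not depend on $d$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Chow forms and dual Chow forms}\label{ssec:chow}

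The irreducible factors of a form in $B_d$ are again forms on $G$, because $\GL_{k+1}$ is connected. For an irreducible $f\in B_d$, let $\Sigma_f\subset G$ and $\widehat\Sigma_f\subset U$ be its zero sets. Let $\nabla_if\in V$ be its gradient with respect to $u_i$. Differentiating the definition of $B_d$ gives
\begin{equation}\label{eq:euler}
u_i(\nabla_jf)=d\,\delta_{ij}f,\qquad
\nabla_0f(gu)=\det(g)^d\sum_j(g^{-1})_{j0}\nabla_jf(u).
\end{equation}
A conormal vector of $\Sigma_f$ at a smooth point $L$ is a homomorphism $V/L\to L$, where we identify $L$ with its affine cone. Its image is spanned by the vectors $\nabla_jf(u)$. A homomorphism of rank one is determined up to scaling by a point $p\in L$ (its image) and a hyperplane $H\supset L$ (its kernel).

We use the following descriptions; see~\cite[Subsection~3.1]{KM}. Here $\TT$ denotes embedded tangent spaces.
\begin{itemize}
\item If $f$ is the Chow form of $X$, a general $L\in\Sigma_f$ meets $X$ in one point $p$. The conormal vector is given by $p$ and $H=\TT_{X,p}+L$.
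\item If $f$ is the dual Chow form of $W$, a general $L\in\Sigma_f$ lies in one hyperplane $H\in W$. The conormal vector is given by $H$ and the point $p$ in which $L$ meets the $k$-plane $(\TT_{W,H})^\vee\subset H$.
\end{itemize}

\begin{lem}\label{lem:both}
An irreducible form is both a Chow form and a dual Chow form if and only if it is the Chow form of a $k$-plane.
\end{lem}

\begin{proof}
The Chow form of a $k$-plane $\Lambda$ is the dual Chow form of $\Lambda^\vee$. Conversely, let $f$ be the Chow form of $X$ and the dual Chow form of $W$. The pairs $(p,H)$ above are dense in the conormal variety of $X$, which has dimension $n-1$. They lie in $X\times W$, which is irreducible of the same dimension. So every point of $X$ lies on every hyperplane in $W$. The linear spans of $X$ and $W$ then have dimensions adding up to at most $n-1=k+\ell$. Hence $X$ is linear.
\end{proof}

Let $F$ be the Chow form of an irreducible variety $X$ of degree $d$. General forms $u_1,\ldots,u_k$ cut $X$ transversely in $d$ smooth points, represented by $p_1,\ldots,p_d\in V$. Comparing zeros in $u_0$ gives the \emph{product formula}
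\begin{equation}\label{eq:product}
F(u)=c\cdot\prod_{\nu=1}^du_0(p_\nu),
\end{equation}
where $c$ and the $p_\nu$ do not depend on $u_0$.

\subsection{Logarithmic derivatives}

Let $D$ be a differential operator on $U$ with constant coefficients which is homogeneous of order $e\ge1$. Then $F^eD\log F$ is a polynomial in $u$ whose coefficients are forms of degree $e$ in the coefficients of $F$.

\begin{lem}\label{lem:factors}
A nonzero $F\in B_d$ satisfies $D\log F=0$ if and only if all its irreducible factors do.
\end{lem}

\begin{proof}
For $F=\prod f_i^{m_i}$ we have $D\log F=\sum m_iD\log f_i$. The $i$-th term is regular away from $f_i=0$. If the sum vanishes, no term has a pole, so each term is a polynomial. It is also homogeneous of degree $-e$, hence zero. The converse is clear.
\end{proof}

\begin{lem}\label{lem:support}
Let $q$ be a form of degree $e\ge1$ on $V$.
\begin{enumerate}
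\item If $F$ is the Chow form of a cycle on $\{q=0\}$, then $q(\partial_0)\log F=0$.
\item If $f\in B_d$ is irreducible and $q(\partial_0)\log f=0$, then $q$ vanishes on the span of $\nabla_0f(u),\ldots,\nabla_kf(u)$ for every $u\in\widehat\Sigma_f$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\kappa:=(-1)^{e-1}(e-1)!$. We have $q(\partial_0)\log u_0(p)=\kappa\,q(p)/u_0(p)^e$, so the first part follows from \eqref{eq:product}. For the second part, $f^eq(\partial_0)\log f$ is congruent to $\kappa\,q(\nabla_0f)$ modulo $f$. Hence $q(\nabla_0f)$ vanishes on $\widehat\Sigma_f$. Now apply the second identity in \eqref{eq:euler}.
\end{proof}

\subsection{Charts}\label{ssec:charts}

In this subsection, $1\le k\le n-2$. Each basis $e_0,\ldots,e_n$ of $V^*$ gives a \emph{chart} of $G$. Its points are the matrices $A=(a_{ij})$ with $0\le i\le k$ and $0\le j\le\ell$, and
\[
u_i=\sum_ja_{ij}e_j+e_{\ell+1+i},\qquad L(A)=\{(v,-Av)\}.
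\]
We write $F(A)$ for the restriction of $F$ to the chart. The chart is the complement of the Chow hypersurface of the $k$-plane $\{e_0=\cdots=e_\ell=0\}$.

The group $\Gamma:=\GL_{k+1}\times\GL_{\ell+1}$ acts on the ring $\mathcal P$ of polynomials in $A$ and on the ring $\cD$ of constant coefficient operators in the $\partial_{ij}=\partial/\partial a_{ij}$. We recall three facts from~\cite{DEP}.
\begin{itemize}
\item We have $\mathcal P=\bigoplus\mathcal P_\lambda$ and $\cD=\bigoplus\cD_\lambda$, where $\lambda$ runs over the partitions with at most $\min(k,\ell)+1$ rows. The $\mathcal P_\lambda$ are irreducible and pairwise non-isomorphic, and $\cD_\lambda$ is dual to $\mathcal P_\lambda$. The space $\mathcal P_\lambda$ is spanned by the matrix entries of the Schur functor $S_\lambda(A)$.
\item The module $\cD_{(2,2)}$ is generated by $\Box^2$, where $\Box:=\partial_{00}\partial_{11}-\partial_{01}\partial_{10}$.
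\item The ideal $J\subset\cD$ generated by $\cD_{(2,2)}$ is the sum of all $\cD_\lambda$ with $\lambda\supset(2,2)$, that is, with $\lambda$ not a hook.
\end{itemize}

\begin{lem}\label{lem:chart}
The form $F$ satisfies \eqref{eq:Q} if and only if $\Box^2\log F(A)=0$ in every chart. In that case $J$ annihilates $\log F(A)$ in every chart. This also holds for forms with coefficients in a finite-dimensional local $\CC$-algebra that are nonzero modulo the maximal ideal.
\end{lem}

\begin{proof}
For $\alpha=e_0$ and $\beta=e_1$, the operator $\Omega_{\alpha\beta}$ restricts to $\Box$ on the chart. Conversely, general $u_0,\ldots,u_k,\alpha,\beta$ are linearly independent, since $k+3\le n+1$. So there is a chart with origin $u$ in which $\alpha=e_0$ and $\beta=e_1$. Finally, block diagonal changes of basis act on the chart through $\Gamma$ and multiply $F$ by constants. Hence all translates of $\Box^2$ annihilate $\log F(A)$.
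\end{proof}

The isomorphism $G\cong\Gr(k,(\PP^n)^*)$ given by $L\mapsto L^\vee$ takes charts to charts by $A\mapsto-A^T$. It exchanges Chow forms and dual Chow forms, and it preserves $\Box$. By Lemma~\ref{lem:chart}, \emph{condition \eqref{eq:Q} is invariant under this duality}.

\subsection{Recognizing Chow hypersurfaces}

We write a matrix with $k+1$ rows and $b+1$ columns in blocks
\begin{equation}\label{eq:blocks}
A=\begin{pmatrix}w&x\\y&z\end{pmatrix},\qquad x=(x_j),\ y=(y_i),\ z=(z_{ij}),
\end{equation}
where $1\le i\le k$ and $1\le j\le b$. Subscripts on functions denote partial derivatives. The gradient of $w-S(x,y,z)$ has rank one if and only if
\begin{equation}\label{eq:eikonal}
S_{z_{ij}}+S_{x_j}S_{y_i}=0\qquad\text{for all }i,j.
\end{equation}

\begin{lem}\label{lem:recognition}
Let $f\in B_d$ be irreducible. Consider $f$ either on a chart or on the matrix space $U$. Assume that, near a point with $f=0$ and $f_w\ne0$, its zero set is a graph $w=S(x,y,z)$, where $S$ satisfies \eqref{eq:eikonal} and $S_{x_jx_m}=0$ for all $j,m$. Then $f$ is a Chow form.
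\end{lem}

\begin{proof}
On the graph put $v:=(1,-S_{x_1},\ldots,-S_{x_b})^T$. This is the first row of the gradient of $f$ divided by $f_w$, so it is a rational function on the zero set of $f$. We have
\[
(Av)_0=S-\sum_jx_jS_{x_j},\qquad(Av)_i=y_i-\sum_jz_{ij}S_{x_j}.
\]
The vector fields $\partial_{x_j}$ annihilate $v$ and $Av$. Now consider $D_{ij}:=\partial_{z_{ij}}+S_{x_j}\partial_{y_i}$. By \eqref{eq:eikonal} we have $D_{ij}S=0$, and therefore
\[
D_{ij}S_{x_m}=\partial_{x_m}(D_{ij}S)-S_{x_jx_m}S_{y_i}=0.
\]
It follows that $D_{ij}$ annihilates $v$ and $Av$ as well. These $b+kb$ vector fields are pointwise independent, and the graph has dimension $b+kb+k$. So the map $(v,Av)$ has rank at most $k$.

On a chart, put $p:=(v,-Av)$. On $U$, put $p:=v$. In both cases $p$ is a point of the corresponding subspace $L$; on $U$ this follows from \eqref{eq:euler}. The closure $X\subset\PP^n$ of the image of $p$ is irreducible of dimension at most $k$, and every $L\in\Sigma_f$ meets $X$. The subspaces that meet $X$ form an irreducible set of codimension at least $k+1-\dim X$ in $G$. Hence $\dim X=k$, and $\Sigma_f$ is the Chow hypersurface of $X$.
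\end{proof}

\section{Quartic Equations}\label{sec:quartic}

Throughout this section, $1\le k\le n-2$.

\subsection{Chow forms are solutions}\label{ssec:forward}

\begin{prop}\label{prop:forward}
Every Chow form and every dual Chow form satisfies \eqref{eq:Q}.
\end{prop}

\begin{proof}
By duality, it is enough to treat the Chow form $F$ of an irreducible variety $X$. Fix general $u_2,\ldots,u_k$. They cut $X$ in a reduced curve. Let $(u_0,u_1)$ vary near a general point.

Near each of the $d$ zeros of $u_1$ on the curve, choose a holomorphic parametrization $t\mapsto p(t)\in V\setminus\{0\}$. We regard linear forms as functions of $t$. The function $u_1$ has a simple zero $\tau=\tau(u_1)$. By \eqref{eq:product}, $\log F$ is the sum of a function independent of $u_0$, which $\Omega_{\alpha\beta}$ annihilates, and $d$ terms of the form $g:=\log u_0(p(\tau))$.

We have $\partial_{0,\alpha}g=(\alpha/u_0)(\tau)$ and $\partial_{1,\beta}\tau=-\beta(\tau)/u_1'(\tau)$. Therefore
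\[
\partial_{1,\beta}\partial_{0,\alpha}g=-\frac1{2\pi i}\oint\frac{\beta}{u_1}\,d\Big(\frac\alpha{u_0}\Big).
\]
The contour is a fixed small circle that surrounds $\tau$ and no zero of $u_0$. Antisymmetrizing in $\alpha$ and $\beta$ gives
\[
\Omega_{\alpha\beta}\,g=\frac1{2\pi i}\oint\frac{\alpha\,d\beta-\beta\,d\alpha}{u_0u_1}.
\]
For each fixed $p\in V$,
\[
\Omega_{\alpha\beta}\frac1{u_0(p)u_1(p)}=\frac{\alpha(p)\beta(p)-\beta(p)\alpha(p)}{u_0(p)^2u_1(p)^2}=0.
\]
Differentiating under the integral yields $\Omega_{\alpha\beta}^2g=0$.
\end{proof}

\subsection{The solutions of the quartics}\label{ssec:converse}

The converse rests on one local identity.

\begin{lem}\label{lem:identity}
Let $\Delta:=\partial_w\partial_z-\partial_x\partial_y$ in four scalar variables, and let $\varphi:=w-S(x,y,z)$ with $S$ holomorphic. If $\Delta^2\log\varphi$ is holomorphic along $\varphi=0$, then
\[
S_z+S_xS_y=0\qquad\text{and}\qquad S_{xx}S_{yy}=0.
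\]
\end{lem}

\begin{proof}
We have $\Delta^2\log\varphi=\sum_{r=1}^4c_r\varphi^{-r}$, where the $c_r$ depend only on $x,y,z$. Since $\varphi,x,y,z$ are coordinates, all $c_r$ vanish. The top coefficient is $c_4=-6(S_z+S_xS_y)^2$, which gives the first identity.

Put $h:=S_{xy}=\Delta\varphi$. Using the first identity, we get $\Delta\log\varphi=h/\varphi$ and $\Delta(1/\varphi)=-h/\varphi^2$. Hence
\[
\Delta^2\log\varphi=-\frac{h^2+h_z+S_yh_x+S_xh_y}{\varphi^2}-\frac{h_{xy}}{\varphi}.
\]
Applying $\partial_x\partial_y$ to the first identity gives
\[
h_z+S_yh_x+S_xh_y+h^2+S_{xx}S_{yy}=0.
\]
So $c_2=S_{xx}S_{yy}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quartic}]
One direction is Proposition~\ref{prop:forward} together with Lemma~\ref{lem:factors}. For the other direction, Lemma~\ref{lem:factors} allows us to consider an irreducible solution $f$.

Choose a chart containing a smooth point of $\Sigma_f$. After permuting rows and columns, we have $f_w\neq0$ at this point, in the notation \eqref{eq:blocks}. On a connected neighborhood, $f$ is a unit times $\varphi=w-S(x,y,z)$. For nonzero $\xi\in\CC^\ell$ and $\eta\in\CC^k$, put
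\[
\partial_\xi:=\sum_j\xi_j\partial_{x_j},\qquad
\partial_\eta:=\sum_i\eta_i\partial_{y_i},\qquad
\partial_{\eta\xi}:=\sum_{i,j}\eta_i\xi_j\partial_{z_{ij}}.
\]
The operator $\Delta:=\partial_w\partial_{\eta\xi}-\partial_\xi\partial_\eta$ is a $\Gamma$-translate of $\Box$. By Lemma~\ref{lem:chart} we have $\Delta^2\log f=0$, so $\Delta^2\log\varphi$ is holomorphic. We apply Lemma~\ref{lem:identity} on the four-dimensional affine subspaces with directions $\partial_w,\partial_\xi,\partial_\eta,\partial_{\eta\xi}$. This gives \eqref{eq:eikonal} and
\[
(\partial_\xi^2S)\cdot(\partial_\eta^2S)=0\qquad\text{for all }\xi,\eta.
\]
Both factors are holomorphic in $(\xi,\eta,x,y,z)$ on a connected domain, so one of them vanishes identically. If it is the first, then $f$ is a Chow form by Lemma~\ref{lem:recognition}. The duality $A\mapsto-A^T$ exchanges the two factors. So if it is the second, then $f$ is a dual Chow form.
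\end{proof}

\subsection{Irreducible components}\label{ssec:components}

\begin{proof}[Proof of Theorem~\ref{thm:components}]
For $2\le s\le d$, let $D_s\subset\PP(B_s)$ be the closure of the set of irreducible dual Chow forms of degree $s$. Let $N\subset\PP(B_d)$ be the closed set of forms that are divisible by an element of some $D_s$. By Theorem~\ref{thm:quartic} and Lemma~\ref{lem:both}, we have $Q_{k,d}\setminus N=C_{k,d}\setminus N$.

We claim that every cycle in $C_{k,d}\cap N$ contains a subcycle $\Lambda+\Lambda'$, where $\Lambda$ and $\Lambda'$ are $k$-planes that span a space of dimension at most $k+1$.

Let $F'\in D_s$ divide the Chow form of the cycle. The Chow variety of $(\PP^n)^*$ is closed, so the irreducible factors of $F'$ are dual Chow forms. By Lemma~\ref{lem:both}, they are the Chow forms of $k$-planes $\Lambda_1,\ldots,\Lambda_s$. The $\ell$-cycle $\sum\Lambda_i^\vee$ is a limit of irreducible varieties. By Bertini's theorem, its intersection with a general subspace of codimension $\ell-1$ is a limit of irreducible curves, and is therefore connected. This intersection is a sum of $s\ge2$ lines, so two of them meet or coincide. Hence $\dim(\Lambda_i^\vee\cap\Lambda_j^\vee)\ge\ell-1$ for some $i\ne j$, which is the claim.

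In particular, cycles without linear components lie outside $N$. Two general $k$-planes span a space of dimension $\min(n,2k+1)\ge k+2$. So moving the linear components of any cycle into general position takes it out of $N$. Thus $C_{k,d}\setminus N$ is dense in $C_{k,d}$, and the first part follows.

For the second part, add to \eqref{eq:Q} the equations $F^{\deg q}q(\partial_0)\log F=0$ for the forms $q$ that define $Y$. They hold on $C_{k,d}(Y)$ by Lemma~\ref{lem:support}. Conversely, let $f$ be an irreducible factor of a solution. By Lemmas~\ref{lem:factors} and~\ref{lem:support}, the images of the conormal vectors of $\Sigma_f$ lie in $Y$. We now use the two descriptions in Subsection~\ref{ssec:chow}.

If $f$ is the Chow form of $X$, then $X\subset Y$. Otherwise $f$ is the dual Chow form of some $W$. For general $H\in W$ and varying $L\subset H$, the points $p$ are dense in the $k$-plane $(\TT_{W,H})^\vee$, so this plane lies in $Y$. Since $Y$ contains only finitely many $k$-planes, $\TT_{W,H}$ is constant. Then $W$ is linear, and $f$ is the Chow form of a $k$-plane in $Y$.
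\end{proof}

\section{Quadratic Equations}\label{sec:quadric}

We identify quadrics with symmetric matrices, so that $q(v)=v^Tqv$. The following fact from linear algebra is where the absence of lines enters.

\begin{lem}\label{lem:nilpotent}
Let $\mathcal Q$ be a linear space of symmetric matrices, and let $M\ne0$ be a symmetric matrix such that $Mq$ is nilpotent for all $q\in\mathcal Q$. Then the quadrics in $\mathcal Q$ have a common nonzero zero in the image of $M$.
\end{lem}

\begin{proof}
Let $T$ be the image of $M$, and assume that there is no such zero. Then the homogeneous map $T\to\mathcal Q^*$ sending $v$ to $(q\mapsto q(v))$ is finite. So its differential is injective at a general $v\in T$. This means that the linear forms $qv$, for $q\in\mathcal Q$, restrict to a spanning set of $T^*$.

Write $v=M\xi$, and choose $q\in\mathcal Q$ such that $qv$ and $\xi$ agree on $T$. As $M$ is symmetric, the annihilator of $T$ is $\ker M$. Hence $Mqv=M\xi=v$, so $Mq$ is not nilpotent. This is a contradiction.
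\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadric}]
Chow forms of cycles on $Y$ satisfy \eqref{eq:q} by Lemma~\ref{lem:support}. For the converse, Lemma~\ref{lem:factors} allows us to consider an irreducible solution $f$. By Lemma~\ref{lem:support}, the vectors $\nabla_if(u)$ span a linear subspace of the cone over $Y$ for every $u\in\widehat\Sigma_f$. Since $Y$ contains no line, the gradient of $f$ has rank at most one on $\widehat\Sigma_f$.

We work on $U$ with the notation \eqref{eq:blocks}, so that $u_0=(w,x)$. The irreducible polynomial $f$ involves $u_0$. After permuting the coordinates of $V$, we thus have $f_w\ne0$ at a general point of $\widehat\Sigma_f$. Near this point, $f$ is a unit times $\varphi=w-S(x,y,z)$, and $S$ satisfies \eqref{eq:eikonal}.

Let $p:=\nabla_0\varphi$, and let $M$ be the Hessian matrix of $\varphi$ with respect to $u_0$. Both are independent of $w$. For $q\in\mathcal Q$, the function
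\[
q(\partial_0)\log\varphi=\frac{\tr(Mq)}{\varphi}-\frac{q(p)}{\varphi^2}
\]
is holomorphic. Hence $q(p)=0$ and $\tr(Mq)=0$ identically.

Let $\delta_q$ be the derivative with respect to $u_0$ in the direction $qp$. Differentiating $q(p)=0$ once and twice with respect to $u_0$ gives
\[
Mqp=0,\qquad\delta_qM=-MqM.
\]
The second identity implies
\[
\delta_q\tr\big((Mq)^r\big)=-r\tr\big((Mq)^{r+1}\big)\qquad\text{for all }r\ge1.
\]
By induction, all these traces vanish. So $Mq$ is nilpotent for every $q\in\mathcal Q$.

Suppose that $M\ne0$ at some point. Lemma~\ref{lem:nilpotent} gives a nonzero $v$ in the image of $M$ with $q(v)=0$ for all $q\in\mathcal Q$. From $Mqp=0$ we get $v^Tqp=0$. The first row of $M$ is zero, so the first coordinate of $v$ is $0$, while that of $p$ is $1$. Thus $p$ and $v$ span a line in $Y$, a contradiction.

Therefore $M=0$, that is, $S_{x_jx_m}=0$ for all $j,m$. By Lemma~\ref{lem:recognition}, $f$ is the Chow form of a variety $X$. The images of the conormal vectors of $\Sigma_f$ lie in $Y$ and sweep out a dense subset of $X$. So $X\subset Y$.
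\end{proof}

\section{Equations of Bounded Degree}\label{sec:optimal}

Let again $1\le k\le n-2$. We first show that $J$ contains all linear relations among the derivatives of the logarithms of Chow forms of $k$-planes. We then pass from these local statements to forms of large degree.

\subsection{Logarithms of linear Chow forms}

\begin{lem}\label{lem:hooks}
Let $A^{(1)},\ldots,A^{(r)}$ be distinct points of a chart, and let $P_1,\ldots,P_r\in\cD$ have no constant term. Assume that
\[
\sum_j(P_j\log g)(A^{(j)})=0
\]
for the Chow form $g$ of a general $k$-plane. Then $P_j\in J$ for all $j$.
\end{lem}

\begin{proof}
The $j$-th summand is a rational function on $\Gr(k,\PP^n)$. It is regular outside the irreducible divisor of $k$-planes that meet $L(A^{(j)})$. These $r$ divisors are distinct, so no summand has a pole, and each is constant. The constants are zero, because there is a $k$-plane with $g\equiv1$ on the chart.

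Fix $j$ and put $A':=A-A^{(j)}$. The Chow form of the $k$-plane spanned by the columns of a matrix $\Theta$ is $\det(u\Theta)$. So for every $(\ell+1)\times(k+1)$-matrix $B$, the function $g=\det(I+A'B)$ is such a Chow form. Its logarithm is
\[
\log g=\sum_{s\ge1}\frac{(-1)^{s-1}}s\tr\big((A'B)^s\big).
\]
By scaling $B$, we see that the part of $P_j$ of order $s$ annihilates $\tr((A'B)^s)$ for all $B$.

These polynomials in $A'$ span a $\Gamma$-submodule of $\mathcal P$. A power sum is an alternating sum of hook Schur functions~\cite[I.3]{Mac}, so
\[
\tr\big((A'B)^s\big)=\sum_{\lambda\vdash s\text{ hook}}\pm\tr\big(S_\lambda(A')S_\lambda(B)\big).
\]
For a hook $\lambda$ that occurs in $\mathcal P$ and for general $B$, the summand is a nonzero element of $\mathcal P_\lambda$. Since $\mathcal P$ is multiplicity free, the submodule contains $\mathcal P_\lambda$ for every hook of size $s$. Hence $P_j$ has no hook components, which means $P_j\in J$.
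\end{proof}

\subsection{Forms of large degree}

Fix $m$, and put $R_d:=(B_d^{\otimes m})^{S_m}$. Then $R:=\bigoplus_dR_d$ is a graded ring, and $Z:=\operatorname{Proj}R$ is the symmetric power $G^m/S_m$. Let $R'\subset R$ be the subalgebra generated by the elements $g^{\otimes m}\in R_1$, where $g$ runs over the Chow forms of $k$-planes. Thus $R'_d$ is spanned by the elements $(g_1\cdots g_d)^{\otimes m}$.

\begin{prop}\label{prop:span}
The following holds for all sufficiently large $d$.
\begin{enumerate}
\item Let $\cA$ be a finite-dimensional local $\CC$-algebra. If $F\in B_d\otimes\cA$ satisfies \eqref{eq:Q} and is nonzero modulo the maximal ideal, then $F^{\otimes m}\in R'_d\otimes\cA$.
\item If $m\le3$, then $R'_d=R_d$.
\end{enumerate}
\end{prop}

\begin{proof}
The sections $g^{\otimes m}$ have no common zero on $Z$, so they define a finite surjective morphism $\nu\colon Z\to Z':=\operatorname{Proj}R'$. The point $\nu(L_1+\cdots+L_m)$ determines the function $g\mapsto\prod g(L_i)$ up to scaling. This function is a product of $m$ irreducible forms on $\Gr(k,\PP^n)$, which determine the $L_i$. So $\nu$ is bijective.

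For large $d$ we have $R'_d=H^0(Z',\cO(d))$, and we fix such a $d$. Membership in $R'_d$ can then be tested in completed local rings, as follows. Let $\zeta=\sum_jm_jL_j\in Z$ with distinct $L_j$. Choose a chart that contains all of them, and write $L_j=L(A^{(j)})$. Let $\widehat\cO$ be the completed local ring of $Z$ at $\zeta$. It consists of the power series in $m$ matrix variables $A_1,\ldots,A_m$, of which $m_j$ are centered at $A^{(j)}$, that are symmetric within each of these clusters. The completed local ring of $Z'$ at $\nu(\zeta)$ is a closed subalgebra $\cO'\subset\widehat\cO$. An element of $R_d$ lies in $R'_d$ if and only if its expansion in the chart lies in $\cO'$ for every $\zeta$. The expansion of $F^{\otimes m}$ is $\prod_iF(A_i)$.

Let $\mathfrak M$ be the space of tuples $h=(h_j)_j$, where $h_j$ is a formal power series at $A^{(j)}$ without constant term. Define the continuous linear map
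\[
\Tr\colon\mathfrak M\longrightarrow\widehat\cO,\qquad h\longmapsto\sum_j\ \sum_{A_i\text{ in cluster }j}h_j(A_i).
\]
If all values $F(A^{(j)})$ are invertible, put $\lambda(F):=\big(\log(F(A)/F(A^{(j)}))\big)_j$. Then
\begin{equation}\label{eq:exp}
\prod_iF(A_i)=\prod_jF(A^{(j)})^{m_j}\cdot\exp\Tr\lambda(F).
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\Tr(h)\in\cO'\qquad\text{whenever $J$ annihilates all }h_j.
\end{equation}
For the Chow form $g$ of a general $k$-plane, the product $\prod_ig(A_i)$ is a unit of $\cO'$. Taking logarithms in \eqref{eq:exp} shows that $\lambda(g)$ lies in the closed subspace $\Tr^{-1}(\cO')\subset\mathfrak M$. A closed subspace of $\mathfrak M$ is the common kernel of the continuous functionals that vanish on it. Such a functional has the form $h\mapsto\sum_j(P_jh_j)(A^{(j)})$, where the $P_j\in\cD$ have no constant term. By Lemma~\ref{lem:hooks}, all $P_j$ lie in $J$. This proves \eqref{eq:claim}.

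Now let $F$ be as in the first part. If all $F(A^{(j)})$ are invertible, then $J$ annihilates $\lambda(F)$ by Lemma~\ref{lem:chart}. By \eqref{eq:claim} and \eqref{eq:exp}, the expansion of $F^{\otimes m}$ lies in $\cO'\otimes\cA$.

For arbitrary $F$, consider the translates $\gamma F$ with $\gamma\in\GL(V)$. They also satisfy \eqref{eq:Q}. The condition that the expansion of $(\gamma F)^{\otimes m}$ lies in $\cO'\otimes\cA$ is a linear condition on the finite-dimensional space $R_d\otimes\cA$, so it is closed in $\gamma$. It holds on the dense open set where all $(\gamma F)(A^{(j)})$ are invertible. Hence it holds for $\gamma=1$. As $\zeta$ was arbitrary, the first part follows.

For the second part, note that $J$ annihilates all polynomials of degree at most three. By \eqref{eq:claim}, $\cO'$ contains all polarized power sums of degree at most three in the centered variables of each cluster. By Weyl's theorem~\cite[Ch.~II.3]{Wey}, the symmetric polynomials in $m_j$ vector variables are generated by the polarized power sums of degree at most $m_j$. Since $m_j\le m\le3$, we get $\cO'=\widehat\cO$ for every $\zeta$.
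\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
The third condition implies the second by Theorem~\ref{thm:quartic}, and the second clearly implies the first. Assume the first condition, and let $d$ be as in Proposition~\ref{prop:span}.

There is a linear functional $\widetilde E$ on $R_d$ with $E(F)=\widetilde E(F^{\otimes m})$. By assumption, $\widetilde E$ vanishes on $R'_d$. If $m\le3$, then $R'_d=R_d$, and so $E=0$.

In general, Proposition~\ref{prop:span} shows that $E$ vanishes at every point of the projective scheme defined by $I_{k,d}$ with values in a finite-dimensional local $\CC$-algebra. By Krull's intersection theorem, $E$ vanishes on that scheme. Hence $E$ lies in the saturation of $I_{k,d}$.
\end{proof}

\end{document}
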